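\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\k}{\mathbf{k}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Ol}{\mathcal{O}}
\newcommand{\Al}{\mathcal{A}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
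\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{propositionA}[theoremA]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Universality of maximal subgroups]{Universality of maximal algebraic subgroups\\ of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected linear algebraic group is the quotient of a maximal connected algebraic subgroup of some Cremona group by a unipotent subgroup if and only if it is not solvable. Moreover, every linear algebraic group becomes a maximal algebraic subgroup after multiplication by one factor $\PGL_m$, and the conjugacy problem for these subgroups contains the orbit problem of every representation. Already in rank four, there are families of arbitrarily large dimension of pairwise non-isomorphic maximal connected algebraic subgroups. The ground field is algebraically closed of characteristic zero.
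\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For $n\geq2$, the \emph{Cremona group} $\Cr_n(\k)=\Bir(\p^n)$ is infinite-dimensional, and a classical way to approach it is to list its \emph{maximal connected algebraic subgroups}. Enriques \cite{Enr} did so for $n=2$. The list for $n=3$ goes back to Enriques and Fano \cite{EF}. It was established by Umemura (see \cite{Ume}), and Blanc, Fanelli and Terpereau \cite{BFT22,BFT23} gave a proof based on the Minimal Model Program. The groups in these lists are very special, and they form countably many isomorphism classes.

\medskip

For $n\geq4$, several series of maximal subgroups are known. Demazure \cite{Dem} studied the subgroups containing a torus of dimension $n$, and Blanc and Floris \cite{BF} studied those acting on Fano fibrations over $\p^1$. Floris and Zikas \cite{FlZ} found continuous families of non-conjugate maximal subgroups isomorphic to $\mathrm{SO}_n$, and Koll\'ar \cite{Kol} gave a maximality criterion for certain $\p^1$-bundles. Some connected algebraic subgroups lie in no maximal one \cite{FFZ,Kol}. In another direction, Fong and Zimmermann \cite{FZ} have carried the three-dimensional classification over to $\Bir(C\times\p^2)$, where $C$ is an irrational curve.

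\medskip

These works lead to two questions, which we study over an algebraically closed field $\k$ of characteristic zero. What does maximality impose on the structure of a group? And can the maximal subgroups be listed in every dimension? We show that, modulo unipotent normal subgroups, maximality in a Cremona group imposes non-solvability and nothing else. We also show that a list in every dimension would classify the orbits of every representation of every linear algebraic group.

\subsection{Main results}

In the first theorem, the group $\Gamma$ need not be connected or reductive.

\begin{theoremA}\label{thm:A}
Let $\Gamma$ be a linear algebraic group and let $W$ be a non-zero $\Gamma$-module. For every sufficiently large $m$, there are an integer $n$ and algebraic subgroups $G_p\subset\Cr_n(\k)$, indexed by the points $p\in\p(W)$, with the following properties.
\begin{enumerate}
\item $G_p\simeq\PGL_m\times\Gamma_p$, where $\Gamma_p$ is the stabiliser of $p$, and $\PGL_m$ has a dense orbit.
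\item Every algebraic subgroup of $\Cr_n(\k)$ containing the factor $\PGL_m$ is contained in $G_p$. Thus $G_p$ is a maximal algebraic subgroup and $G_p^\circ$ is a maximal connected algebraic subgroup.
\item The groups $G_p$ and $G_{p'}$ are conjugate if and only if $p'\in\Gamma p$. The same holds for $G_p^\circ$ and $G_{p'}^\circ$.
\end{enumerate}
\end{theoremA}

Taking $W=\k$, we see that \emph{every linear algebraic group is a direct factor of a maximal algebraic subgroup of a Cremona group}. Taking $\Gamma=\GL_r$ and $W=\End(\k^r)^{\oplus2}\oplus\k$, we see that the classification of maximal connected algebraic subgroups contains that of pairs of matrices up to simultaneous conjugation, the standard wild problem.

An auxiliary factor cannot be avoided when $\Gamma$ is connected and solvable. For all other connected groups, it suffices to enlarge the unipotent radical, and the rank of the Cremona group is then under control.

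\begin{theoremA}\label{thm:B}
Let $H\subset\GL_r$ be a connected closed subgroup. The following are equivalent.
\begin{enumerate}
\item $H$ is not solvable.
\item For some $n\geq1$, the group $H$ is the quotient of a maximal connected algebraic subgroup of $\Cr_n(\k)$ by a unipotent normal subgroup.
\item For every $n\geq10r^2$, there is a maximal connected algebraic subgroup of $\Cr_n(\k)$ which has a dense orbit and is isomorphic to $U\rtimes H$, with $U$ unipotent.
\end{enumerate}
\end{theoremA}

Consequently, the Levi subgroups of maximal connected algebraic subgroups of Cremona groups are exactly the connected reductive groups other than tori. By Theorem~\ref{thm:A}, their radicals are exactly the connected solvable linear groups.

The change of behaviour occurs immediately after the classical range.

\begin{theoremA}\label{thm:C}
Let $n\geq4$. Every non-zero form $f$ of degree at least $2$ in $n-2$ variables defines a maximal connected algebraic subgroup $G_f\subset\Cr_n(\k)$ with a dense orbit, in such a way that the following are equivalent.
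\begin{enumerate}
\item $G_f$ and $G_{f'}$ are conjugate.
\item $G_f$ and $G_{f'}$ have isomorphic Lie algebras.
\item $f$ and $f'$ differ by a linear change of variables.
\end{enumerate}
\end{theoremA}

For instance, binary forms of degree $d\geq4$ give $d-3$ moduli of isomorphism classes in $\Cr_4(\k)$. Every plane curve can be recovered from a maximal subgroup of $\Cr_5(\k)$.

\medskip

Fong and Zimmermann observe that $\Bir(C\times\p^2)$ has far fewer maximal subgroups when $g(C)\geq2$ than when $g(C)=1$. Our last theorem measures this difference when the fibre dimension is arbitrary. It also covers non-linear groups.

\begin{theoremA}\label{thm:D}
Let $H$ be a connected algebraic group.
\begin{enumerate}
\item Let $A$ be the largest quotient of $H$ which is an abelian variety. For suitable $m$ and $n$, the group $\PGL_m\times H$ is isomorphic to a maximal connected algebraic subgroup of $\Bir(A\times\p^n)$.
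\item Assume that $H$ is linear, and let $C$ be a smooth projective curve. Then $H$ is a direct factor of a maximal connected algebraic subgroup of $\Bir(C\times\p^n)$ for some $n$ if and only if $g(C)\leq1$ or $H$ is reductive.
\end{enumerate}
\end{theoremA}

The closest earlier realisation theorems are biregular. Every connected algebraic group is the connected automorphism group of a smooth projective variety, by Brion \cite{Bri}. Every linear algebraic group is the automorphism group of a finite-dimensional algebra, by Gordeev and Popov \cite{GP}, and of a blow-up of a projective space, by Florence \cite{Flo}. These results do not address maximality in the birational group, and they include the connected solvable linear groups, which are never maximal in a Cremona group.

\subsection{Plan of the article}

We do not use the Sarkisov program. If a connected group acts faithfully and transitively on a variety, not necessarily complete, and accounts for all its regular vector fields, then it is maximal. Section~\ref{s:prelim} contains this elementary observation and the obstruction for solvable groups. The main task is then to construct rational homogeneous varieties with prescribed vector fields.

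\medskip

Section~\ref{s:frames} does this with homogeneous spaces under $\PGL_m$. The group $\Gamma$ enters through a truncated tensor algebra, a device that we borrow from \cite{GP}. Section~\ref{s:bundles} does it with affine bundles over flag varieties, given by a single weighted equation. They should be compared with the Umemura bundles of \cite{BFT23}. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:C} are deduced in Section~\ref{s:proofs}.

\medskip

In Section~\ref{s:base} we prove Theorem~\ref{thm:D}. The same analysis gives the following statement. Its proof uses a stably rational irrational threefold, an idea due to Fanelli, Floris and Zimmermann \cite{FFZ}. The examples of \cite{FFZ,Kol} have a non-trivial unipotent radical, whereas ours is simple.

\begin{propositionA}\label{prop:E}
For suitable $m$ and $n$, there is an algebraic subgroup of $\Cr_n(\mathbb C)$ isomorphic to $\PGL_m$ which lies in no maximal connected algebraic subgroup.
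\end{propositionA}

\subsection{Notations and conventions}
\begin{itemize}
\item Varieties are irreducible and defined over $\k$, unless another field is named. They need not be complete.
\item The modules that we choose for algebraic groups are rational and finite-dimensional, and $\p(W)$ is the space of lines in $W$.
\item The neutral component of $G$ is $G^\circ$, and the tangent bundle of $X$ is $T_X$.
\item An \emph{algebraic subgroup} of $\Bir(X)$ is an algebraic group with a faithful rational action on $X$. A connected one is called \emph{maximal} if it lies in no larger connected algebraic subgroup.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Algebraic subgroups and vector fields}

We use the following standard facts; see \cite{Wei,Dem,RUvS}. A rational action becomes regular on a suitable birational model, and its image in $\Bir(X)$ is an algebraic subgroup. An inclusion between algebraic subgroups is a closed immersion of algebraic groups. The Lie algebra of an algebraic subgroup embeds into the space of rational vector fields on $X$, compatibly with conjugation.

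\begin{lemma}\label{lem:criterion}
Let $G$ be a connected algebraic group acting regularly, faithfully and transitively on $X$. Every algebraic subgroup $G'\subset\Bir(X)$ containing $G$ satisfies $\Lie(G')\subset H^0(X,T_X)$. In particular, $G$ is maximal if $\Lie(G)=H^0(X,T_X)$.
\end{lemma}

\begin{proof}
The space $\Lie(G')$ is finite-dimensional and $G$-stable. The locus where all its elements are regular is therefore a non-empty $G$-stable open subset, so it is $X$. If $\Lie(G)=H^0(X,T_X)$ and $G'$ is connected, then $G'=G$ by dimension.
\end{proof}

\subsection{Two results from invariant theory}

\begin{theorem}[Rosenlicht \cite{Ros}]\label{thm:Ros}
Let an algebraic group act on a variety. There are finitely many invariant rational functions which are regular on a dense stable open subset and separate the orbits in it.
\end{theorem}

\begin{theorem}[Miyata \cite{Miy}]\label{thm:Miy}
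Let $F$ be any field and let $K$ be a group of invertible upper triangular matrices of size $N$ over $F$. Then $F(x_1,\dots,x_N)^K$ is purely transcendental over $F$.
\end{theorem}

\subsection{Groups that are not maximal}

The next lemma is the mechanism behind the ascending chains of \cite{FoZ,FFZ,Kol}.

\begin{lemma}\label{lem:enlarge}
Let $G\subset\Bir(X)$ be a connected algebraic subgroup, and let $N\subset G$ be a non-trivial normal vector subgroup. Suppose that there is a non-constant $t\in\k(X)^N$ such that $\k+\k t$ is $G$-stable. Then $G$ is not maximal.
\end{lemma}

\begin{proof}
The polynomials in $t$ of degree at most $j$ form a $G$-module $F_j$, and $N$ is a $G$-module by conjugation. Let $\nu\otimes\varphi\in N\otimes F_j$ act by $x\mapsto(\varphi(x)\nu)\cdot x$. As the elements of $F_j$ are $N$-invariant, this defines a rational action of $(N\otimes F_j)\rtimes G$. Its image is a connected algebraic subgroup containing $G$. For $0\neq\partial\in\Lie(N)$, its Lie algebra contains the independent vector fields $\partial,t\partial,\dots,t^j\partial$. It is thus larger than $G$ for $j\geq\dim G$.
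\end{proof}

\begin{proposition}\label{prop:solvable}
A non-trivial connected solvable linear algebraic subgroup $G\subset\Bir(X)$ is never maximal.
\end{proposition}

\begin{proof}
If $G\simeq\G_m^s$, the action is generically free. By Hilbert's Theorem 90, $X$ is equivariantly birational to $\G_m^s\times Y$ with the trivial action on $Y$. Hence $G\subsetneq\PGL_{s+1}\subset\Bir(X)$.

Otherwise there are connected normal subgroups $1=G_0\subset G_1\subset\dots\subset G_s=G$ with $\dim G_i=i$ and $G_1\simeq\G_a$. Let $i$ be the largest index with $\k(X)^{G_i}\neq\k$. If $i=s$, we apply Lemma~\ref{lem:enlarge} to $N=G_1$ and a non-constant $G$-invariant function.

Assume that $i<s$. The one-dimensional connected linear group $G_{i+1}/G_i$ acts on $\k(X)^{G_i}$ without non-constant invariants, so this field is that of $\p^1$. The solvable group $G$ fixes a point of this line. Hence $\k(X)^{G_i}=\k(t)$ with $\k+\k t$ stable under $G$. If $i\geq1$, Lemma~\ref{lem:enlarge} applies again. If $i=0$, then $G\subsetneq\PGL_2=\Bir(X)$.
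\end{proof}

\section{Homogeneous spaces under $\PGL_m$}\label{s:frames}

In this section, $\Gamma$ is a linear algebraic group and $W\neq0$ is a $\Gamma$-module. We choose a faithful $\Gamma$-module $W'$ and set $M=W\oplus W'\oplus\k$, with the trivial action on the last summand. Then $\dim M\geq2$, and the subgroup $\Gamma\subset\GL(M)$ contains no scalar other than $1$.

\subsection{Truncated tensor algebras}

\begin{lemma}\label{lem:lines}
There are $d\geq2$ and lines $\ell_p\subset M^{\otimes d}$, for $p\in\p(W)$, such that $g\in\GL(M)$ sends $\ell_p$ to $\ell_{p'}$ if and only if $g\in\k^*\gamma$ for some $\gamma\in\Gamma$ with $\gamma p=p'$.
\end{lemma}

\begin{proof}
By Chevalley's theorem, the image of $\Gamma$ in $\PGL(M)$ is the stabiliser of a line in some $\PGL(M)$-module $N$. After a twist by a power of the determinant, $N$ is a homogeneous polynomial $\GL(M)$-module. It then embeds into a sum of copies of one tensor power of $M$. By Schur--Weyl duality, $\det^2$ occurs at least twice in $M^{\otimes2\dim M}$, so $\det^{2j}$ occurs at least $2^j$ times in $M^{\otimes2j\dim M}$. A further twist of $N$ therefore embeds into a single tensor power $M^{\otimes(d-1)}$, with $d\geq2$.

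We obtain a line $\ell\subset M^{\otimes(d-1)}$ whose stabiliser in $\GL(M)$ is $\k^*\Gamma$. Viewing $p$ as a line in $M$, we take $\ell_p=\ell\otimes p$.
\end{proof}

\begin{definition}
Let $\Lambda(p)$ be the quotient of the tensor algebra of $M$ by $\ell_p$ and by all tensors of degree greater than $d$. It is a graded associative algebra, whose dimension $a$ does not depend on $p$. For $\mu\in\k^*$, let $\delta_\mu$ be its automorphism acting by $\mu^i$ in degree $i$. We denote by $K_p\subset\GL(\Lambda(p))$ the group generated by the $\delta_\mu$ and the left multiplications by units.
\end{definition}

Write $\Lambda=\Lambda(p)$, and let $\Lambda_+$ be its ideal of elements of positive degree. Then $K_p=(1+\Lambda_+)\rtimes T_p$, where $T_p\simeq\G_m^2$ is generated by the scalars and the $\delta_\mu$. So $K_p$ is connected and solvable, of dimension $a+1$. Every $\gamma\in\Gamma$ induces a graded algebra isomorphism $\Lambda(p)\to\Lambda(\gamma p)$, still denoted by $\gamma$, which conjugates $K_p$ to $K_{\gamma p}$.

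\begin{lemma}\label{lem:K}
The following hold.
\begin{enumerate}
\item The only linear endomorphisms of $\Lambda(p)$ commuting with $K_p$ are the scalars.
\item If a linear isomorphism $g\colon\Lambda(p)\to\Lambda(p')$ conjugates $K_p$ to $K_{p'}$, then $g\in K_{p'}\gamma$ for a unique $\gamma\in\Gamma$ with $\gamma p=p'$.
\end{enumerate}
In particular, the normaliser of $K_p$ in $\GL(\Lambda(p))$ is $K_p\rtimes\Gamma_p$.
\end{lemma}

\begin{proof}
(1) An endomorphism commuting with the left multiplications is the right multiplication by some element. If it commutes with the $\delta_\mu$, that element has degree zero.

(2) Put $\Lambda'=\Lambda(p')$. Maximal tori of $K_{p'}$ are conjugate, so we may assume that $gT_pg^{-1}=T_{p'}$. The weight spaces of these tori are the graded pieces, so $g$ sends graded pieces to graded pieces. It also conjugates the unipotent radicals, hence the left multiplications by $\Lambda_+$ to those by $\Lambda'_+$. Therefore $g$ sends $(\Lambda_+)^i=\bigoplus_{j\geq i}\Lambda_j$ onto $(\Lambda'_+)^i$ for all $i$, and so it preserves degrees.

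After rescaling, $g(1)=1$. The conjugate of the left multiplication by $b\in\Lambda$ is a left multiplication, and evaluation at $1$ shows that it is the multiplication by $g(b)$. Thus $g$ is a graded algebra isomorphism. It is induced by an element of $\GL(M)$ sending $\ell_p$ to $\ell_{p'}$, so $g=\delta_\mu\gamma$ with $\gamma p=p'$, by Lemma~\ref{lem:lines}.

For uniqueness, suppose that $\gamma\in\Gamma_{p'}$ lies in $K_{p'}$. It fixes $1$, so it is some $\delta_\mu$. It is then a scalar on $M$, and $\gamma=1$.
\end{proof}

\subsection{The varieties $X_p$ and their vector fields}

Fix $m\geq a+2$ and set $S=\PGL_m$. Note that $\dim S>(\dim M)^2\geq\dim\Gamma$.

\begin{definition}\label{def:Xp}
Let $I_p\subset\Hom(\Lambda(p),\k^m)$ be the open subset of injective linear maps. The group $K_p$ acts freely on it by precomposition, and we set $X_p=I_p/K_p$.
\end{definition}

The group $\GL_m$ acts transitively on $I_p$. Hence $X_p$ exists as a homogeneous space, and $I_p\to X_p$ is a $K_p$-torsor. The stabiliser of the class $[\iota]$ of $\iota\in I_p$ is
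\[
E_\iota=\{g\in\GL_m\mid g\iota\in\iota K_p\}.
\]
It contains the scalars, so the simple group $S$ acts faithfully and transitively on $X_p$. The dimension $n=ma-a-1$ of $X_p$ is independent of $p$.

Each $\gamma\in\Gamma$ gives an $S$-equivariant isomorphism $X_p\to X_{\gamma p}$, $[\iota]\mapsto[\iota\gamma^{-1}]$. By Lemma~\ref{lem:K}, the resulting action of $\Gamma_p$ on $X_p$ is free. Since $S$ has trivial centre, $S\times\Gamma_p$ acts faithfully.

\begin{lemma}\label{lem:rational}
The variety $X_p$ is rational. More generally, its twist by any $\Gamma_p$-torsor over a field $F\supset\k$ is rational over $F$.
\end{lemma}

\begin{proof}
The twist of $\Lambda(p)$ is a graded $F$-algebra $\Lambda'$, and the twist $K'$ of $K_p$ is generated by its units and its grading. The twist of $X_p$ is the quotient by $K'$ of an open subset of the vector space $\Hom(\Lambda',F^m)$. The group $K'(F)$ is Zariski dense in $K'$, and it acts by triangular matrices in a homogeneous basis of $\Lambda'$ ordered by degree. We conclude by Theorem~\ref{thm:Miy}.
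\end{proof}

\begin{proposition}\label{prop:fieldsX}
We have $\Ol(X_p)=\k$ and $H^0(X_p,T_{X_p})=\Lie(S\times\Gamma_p)$.
\end{proposition}

\begin{proof}
We drop the index $p$ from $\Lambda$, $K$, $I$ and $X$. Put $V=\Hom(\Lambda,\k^m)$ and $\mf k=\Lie(K)$. The complement of $I$ in $V$ has codimension $m-a+1\geq3$. Hence $\Ol(I)=\k[V]$ and $H^1(I,\Ol_I)=0$. As $K$ contains the scalars, $\Ol(X)=\k[V]^K=\k$.

The torsor $q\colon I\to X$ gives a $K$-equivariant exact sequence
\[
0\to\Ol_I\otimes\mf k\to\Ol_I\otimes V\to q^*T_X\to0,
\]
in which $\xi\in\mf k$ is sent to the linear vector field $\iota\mapsto\iota\xi$. The sequence remains exact on global sections, and $H^0(X,T_X)=H^0(I,q^*T_X)^K$.

We first take invariants under the scalars of $K$, which is an exact operation. The polynomial vector fields on $V$ invariant under scalars are the linear ones, so we obtain the $K$-module
\[
\bigl(\mf{gl}_m\otimes\End(\Lambda)\bigr)/(1\otimes\mf k)
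=\bigl(\mf{sl}_m\otimes\End(\Lambda)\bigr)\oplus\bigl(\End(\Lambda)/\mf k\bigr),
\]
where $K$ acts on $\End(\Lambda)$ by conjugation. By Lemma~\ref{lem:K}(1), the invariants of the first summand form $\mf{sl}_m$. As $K$ is connected, the invariants of the second form $\mf n/\mf k$, where $\mf n$ is the Lie algebra of the normaliser of $K$. By Lemma~\ref{lem:K}(2), this quotient is $\Lie(\Gamma_p)$.
\end{proof}

\subsection{Equivariant birational maps}

\begin{proposition}\label{prop:maps}
Let $\varphi\colon X_p\rat X_{p'}$ be a birational map with $\varphi S\varphi^{-1}=S$. Then $\varphi=s\circ\gamma$ for some $s\in S$ and some $\gamma\in\Gamma$ with $\gamma p=p'$.
\end{proposition}

\begin{proof}
The map $\varphi$ is equivariant with respect to an automorphism $\alpha$ of the algebraic group $S$. Both varieties are homogeneous, so $\varphi$ is an isomorphism and $\alpha$ sends stabilisers to stabilisers.

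The group $E_\iota$ contains all elements of $\GL_m$ fixing the image of $\iota$ pointwise, and these act transitively on the complement of that image. So the image of $\iota$ is the largest proper $E_\iota$-stable subspace of $\k^m$. It has codimension at least $2$, hence $E_\iota$ preserves no hyperplane. On the other hand, $E_\iota$ preserves a line, because $K_p$ is connected and solvable. An outer automorphism of $S$ exchanges stabilisers of lines with stabilisers of hyperplanes, so $\alpha$ is inner.

We may thus assume that $\varphi$ is $S$-equivariant. Write $\varphi([\iota])=[\iota']$. Then $E_\iota=E_{\iota'}$, so $\iota$ and $\iota'$ have the same image. Restricting to this image gives $\iota K_p\iota^{-1}=\iota'K_{p'}\iota'^{-1}$. By Lemma~\ref{lem:K}, we have $\iota'^{-1}\iota\in K_{p'}\gamma$ with $\gamma p=p'$, that is, $[\iota']=[\iota\gamma^{-1}]$. The equivariant maps $\varphi$ and $\gamma$ agree at one point, hence everywhere.
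\end{proof}

\section{Affine bundles over flag varieties}\label{s:bundles}

\subsection{The construction}\label{ss:construction}

Let $M$ now be an irreducible module of dimension at least $2$ for a connected reductive group. Let $B\subset\p(M)$ be the closed orbit, $\widehat B\subset M$ the affine cone over it, and $\Al=\bigoplus\Al_j$ the coordinate ring of $\widehat B$. The flag variety $B$ is rational of positive dimension and spans $\p(M)$. Moreover, $H^1(B,\Ol_B)=0$, we have $\Al_j=H^0(B,\Ol_B(j))$, and $\Al$ is Cohen--Macaulay; see \cite[Chapter 3]{BK}. We fix the following data.
\begin{itemize}
\item An integer $c\in\{1,2\}$.
\item A vector space $Z=Z_1\oplus\dots\oplus Z_t$, where the coordinates on $Z_i$ have degree $a_i$ and
\begin{equation}\label{eq:weights}
a_1\geq3,\qquad a_{i+1}\geq a_i+c,\qquad a_t<2a_1.
\end{equation}
\item A polynomial $f(x,z)\in\Al\otimes\k[Z]$, homogeneous of degree $D>a_t+c$, which has degree less than $c$ in $x$ and satisfies $f(0,z)\neq0$.
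\end{itemize}
Let $Y$ be the vector space $\Al_c$, with coordinates of degree $D-c$. A point $y\in Y$ is a form that can be evaluated at $x\in\widehat B$. We set
\[
P=\Ol(\widehat B\times Z\times Y),\qquad Q=y(x)-f(x,z)\in P_D,\qquad R=P/(Q).
\]
Let $\widehat X\subset\Spec R$ be the open subset $\{x\neq0\}$, and let $X=\widehat X/\G_m$, where $\G_m$ acts through the grading. We denote by $\pi\colon X\to B$ the projection.

For $x\neq0$, the linear form $y\mapsto y(x)$ is non-zero. So $X$ is an affine bundle over the total space of the vector bundle $\bigoplus Z_i\otimes\Ol_B(a_i)$. In particular $X$ is smooth and rational, and
\begin{equation}\label{eq:dim}
\dim X=\dim B+\dim Z+\dim\Al_c-1.
\end{equation}
The ring $R$ is Cohen--Macaulay, and the complement $\{x=0,\ f(0,z)=0\}$ of $\widehat X$ in $\Spec R$ has codimension $\dim B+1\geq2$. Therefore
\begin{equation}\label{eq:sections}
\Ol(\widehat X)=R,\qquad H^0(X,\pi^*\Ol_B(j))=R_j.
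\end{equation}

\subsection{Description of the automorphism group}

Let $\widehat G$ be the group of graded automorphisms of $R$, acting on $\Spec R$. It is a linear algebraic group, whose Lie algebra consists of the derivations of degree zero. It preserves $R_1=\Al_1$, hence $\widehat X$, and so it acts on $X$. An element acting trivially on $X$ acts on the torsor $\widehat X$ through a unit of $\Ol(X)=\k$. Thus
\[
G=\widehat G/\G_m
\]
acts faithfully on $X$.

Let $L$ be the group of all $g=(g_0,\dots,g_t)\in\GL(M)\times\prod\GL(Z_i)$ such that $g_0(\widehat B)=\widehat B$ and $f\circ g=\lambda f$ for some $\lambda\in\k^*$. Letting $g$ act on $Y$ by $y\mapsto\lambda\,y\circ g_0^{-1}$, we embed $L$ into $\widehat G$. The image contains the group $\G_m$ defining the grading.

\begin{proposition}\label{prop:structure}
We have $\widehat G=U\rtimes L$, where $U$ is a unipotent group acting transitively on every fibre of $\pi$.
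\end{proposition}

\begin{proof}
An element $\varphi\in\widehat G$ preserves the subalgebra $\Al\subset R$ generated by $R_1$. The ring $P$ is a polynomial ring over $\Al$ with generators of degree less than $D$, and $P_j=R_j$ for $j<D$. So $\varphi$ lifts uniquely to a graded automorphism of $P$, which multiplies $Q$ by some $\lambda\in\k^*$. It preserves the ideal $J\subset P$ generated by $\Al_c$. By \eqref{eq:weights} and $D-c>a_t$, we have
\[
P_{a_i}=Z_i^*\oplus\Al_{a_i}\oplus\bigoplus_{j<i}\Al_{a_i-a_j}\otimes Z_j^*,
\]
and all summands but the first lie in $J$. Hence the actions on $\Al_1$ and on the spaces $(P/J)_{a_i}=Z_i^*$ define a homomorphism $\widehat G\to\GL(M)\times\prod\GL(Z_i)$. Let $g$ be the image of $\varphi$. Since $Q\equiv-f$ modulo $J$, we get $f\circ g\equiv\lambda f$ modulo $J$. Both sides have degree less than $c$ in $x$, so they are equal and $g\in L$. This homomorphism is thus a retraction onto $L$. Let $U$ be its kernel.

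For $\varphi\in U$ we have $\lambda=1$. By degree, the $Y$-component of $\varphi$ has the form $\beta(y)+h(x,z)$ with $\beta$ linear. Comparing the terms in $y$ in $Q\circ\varphi=Q$ gives $\beta=\mathrm{id}$. So $\varphi$ adds to each generator of $P$ a polynomial in generators of smaller degree, and $U$ is unipotent.

Let $\psi\in\bigoplus\Al_{a_i}\otimes Z_i$. The polynomial $f(x,z+\psi(x))-f(x,z)$ lies in $J$. It can therefore be written $\sum h_j(x,z)y_j(x)$, with $y_j\in\Al_c$ and $h_j$ homogeneous of degree $D-c$. Then
\[
(x,z,y)\mapsto\Bigl(x,\ z+\psi(x),\ y+\sum h_j(x,z)y_j\Bigr)
\]
belongs to $U$. Above a given $x\neq0$, these maps move $z$ arbitrarily. For $y_1,y_2\in\Al_c$ and $h\in\Al_{D-2c}$, the map
\[
(x,z,y)\mapsto\bigl(x,\ z,\ y+h(x)(y_1(x)y_2-y_2(x)y_1)\bigr)
\]
belongs to $U$ as well. Choosing $h(x)y_1(x)=1$, we can add to $y$ any $y_2$ with $y_2(x)=0$. This proves transitivity on the fibres.
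\end{proof}

\begin{proposition}\label{prop:fieldsR}
We have $H^0(X,T_X)=\Lie(G)$.
\end{proposition}

\begin{proof}
Let $\theta\in H^0(X,T_X)$. The bundle $\Omega^1_B(2)$ is globally generated, so $T_B$ is a subbundle of a sum of copies of $\Ol_B(2)$. By \eqref{eq:sections} and $R_2=\Al_2$, every section of $\pi^*\Ol_B(2)$ comes from $B$. It follows that $d\pi(\theta)$ is the pull-back of a vector field $\theta_B$ on $B$.

Since $H^1(B,\Ol_B)=0$, the field $\theta_B$ lifts to a $\G_m$-invariant vector field on the torsor $\widehat B\setminus\{0\}$. Together with $\theta$, this lift defines a $\G_m$-invariant vector field on $\widehat X=X\times_B(\widehat B\setminus\{0\})$. By \eqref{eq:sections}, it is a derivation of $R$ of degree zero, so it belongs to $\Lie(\widehat G)$.
\end{proof}

Combining these two propositions with Lemma~\ref{lem:criterion}, we obtain:

\begin{corollary}\label{cor:maximal}
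Suppose that $L^\circ$ acts transitively on $B$. Then $G^\circ=U\rtimes(L^\circ/\G_m)$ acts transitively on the rational variety $X$ and is a maximal connected algebraic subgroup of $\Bir(X)$.
\end{corollary}

\subsection{Prescribing the group $L$}

Let $H\subset\GL_r$ be connected, closed and not solvable. The module $\k^r$ then has a composition factor $M$ of dimension at least $2$. The image of $H$ in $\GL(M)$ is reductive, so $M$ defines $B$, $\widehat B$ and $\Al$ as above, and $H$ acts transitively on $B$. Put $V=\k^r\oplus M$ and $s=\dim V\leq2r$.

\begin{lemma}\label{lem:fixer}
There is a one-dimensional $H$-module $N$ with the following property. Let $e\geq0$ and $Z'=V^{\oplus2s}\oplus N\oplus\k^{\oplus e}$, with the trivial action on $\k^{\oplus e}$, seen as a sum of $2s+1+e$ blocks. Then there are $H$-invariants $f_1,\dots,f_l\in\Al\otimes\k[Z']$ such that:
\begin{enumerate}
\item each $f_j$ is homogeneous in every block, and homogeneous of degree $0$ or $1$ in $x$;
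\item every block-diagonal linear automorphism of $M\oplus Z'$ which preserves $\widehat B$ and fixes all the $f_j$ comes from a unique element of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=(v_1,\dots,v_{2s})$ for a point of $V^{\oplus2s}$. Choose $H$-invariant rational functions $\rho_j(v)$ separating general orbits, as in Theorem~\ref{thm:Ros}. For $x\in\widehat B\subset V$, let $\sigma_1(x,v),\dots,\sigma_s(x,v)$ be the coordinates of $x$ in the basis $v_1,\dots,v_s$. These rational functions are $H$-invariant and linear in $x$.

By unique factorisation, the denominators of the $\rho_j$ in lowest terms are semi-invariant. Their product with $\det(v_1,\dots,v_s)$ is a semi-invariant $q$. Choose $N$, with coordinate $w$, such that $wq$ is invariant. Consider the invariant polynomials $wq$, $wq\rho_j$, $wq\sigma_i$ and the coordinates of $\k^{\oplus e}$. We let $f_1,\dots,f_l$ be their non-zero multihomogeneous components, which are again invariant. Then (1) holds.

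Let $g$ be as in (2), acting by $g_i$ on the $i$-th copy of $V$. It fixes the $\rho_j$. For general $v$ there is thus $h(v)\in H$ with $g_iv_i=h(v)v_i$ for all $i$. As an element of $\GL(V)$, $h(v)$ is determined by the basis $(v_1,\dots,v_s)$, and also by the basis $(v_{s+1},\dots,v_{2s})$. So it does not depend on the general point $v$. Composing with its inverse, we may assume that all $g_i$ are trivial. As $g$ fixes the $\sigma_i$, it is then trivial on $\widehat B$, hence on $M$. As it fixes $wq$ and the last $e$ coordinates, it is the identity. Uniqueness holds because $V$ is faithful.
\end{proof}

\begin{proposition}\label{prop:prescribe}
For every $n\geq10r^2$, the data of \S\ref{ss:construction} can be chosen such that $\dim X=n$ and $L=\G_m\times H$, where $\G_m$ defines the grading and $H$ acts transitively on $B$.
\end{proposition}

\begin{proof}
Take $c=2$ and $Z=\k\oplus\k\oplus Z'$, with $Z'$ as in Lemma~\ref{lem:fixer}. Let $u_1,u_2$ be the coordinates on the first two blocks, on which $H$ acts trivially. There are $t=2s+3+e$ blocks. Choose an odd integer $a>2t$ and put $a_i=a+2(i-1)$, so that \eqref{eq:weights} holds.

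The degrees $a$ and $a+2$ of $u_1$ and $u_2$ are coprime. Hence the number of monomials in $u_1,u_2$ of a given degree tends to infinity with that degree. For large $D$, we can therefore choose monomials $b_0,\dots,b_l$ in $u_1,u_2$ such that
\[
f=b_0u_1^{a+2}+b_0u_2^{a}+\sum_{j=1}^l b_jf_j
\]
is homogeneous of degree $D$, and such that $b_0u_1^{a+2},b_0u_2^a,b_1,\dots,b_l$ are pairwise distinct. Then $f$ has degree at most $1$ in $x$, and $f(0,z)\neq0$. It is $H$-invariant, so $\G_m\times H$ maps to $L$.

Let $g\in L$ multiply $u_1,u_2$ by $\alpha_1,\alpha_2$. The first two terms of $f$ give $\alpha_1^{a+2}=\alpha_2^a$. Hence $(\alpha_1,\alpha_2)=(\mu^a,\mu^{a+2})$ for a unique $\mu\in\G_m$. After composition with $\mu^{-1}$, the element $g$ fixes $u_1,u_2$ and the first two terms, so $f\circ g=f$. Comparing the coefficients of the $b_j$, we see that $g$ fixes every $f_j$. By Lemma~\ref{lem:fixer}, it comes from a unique element of $H$. Thus $L=\G_m\times H$.

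Finally, \eqref{eq:dim} gives $\dim X=\dim B+2s^2+2+\dim\Al_2+e$. Since $r\geq2$,
\[
\dim B+2s^2+2+\dim\Al_2\leq(r-1)+8r^2+2+\tfrac12r(r+1)\leq10r^2.
\]
So $\dim X=n$ for a suitable $e\geq0$.
\end{proof}

\subsection{When the base is a line}\label{ss:line}

Let $V$ be a vector space of dimension $n-2\geq2$, and let $f\neq0$ be a form of degree $d\geq2$ on $V$. We apply \S\ref{ss:construction} with $B=\p^1$, $c=1$, $Z=Z_1=V$, $a_1=3$ and $D=3d$. Thus $\Al=\k[x_0,x_1]$ and
\[
Q=x_0y_0+x_1y_1-f(z),\qquad\dim X=n.
\]
Here $L=\GL_2\times\Aut(f)$, where $\Aut(f)\subset\GL(V)$ is the stabiliser of the line $\k f$. We write $G_f$ for the group $G^\circ$. Its Lie algebra is
\[
\mf g_f=\mf u\rtimes(\mf{sl}_2\oplus\mf a),\qquad\mf u=\Lie(U),\quad\mf a=\Lie(\Aut(f)).
\]

For $\varphi\in\Al_3$, $v\in V$ and $h\in(\Al\otimes\k[V])_{3d-2}$, we define
\[
\tau_{\varphi,v}=\varphi\,\partial_v+\frac{\partial_vf}{3}
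\Bigl(\frac{\partial\varphi}{\partial x_0}\partial_{y_0}+\frac{\partial\varphi}{\partial x_1}\partial_{y_1}\Bigr),
\qquad
\eta_h=h\,(x_1\partial_{y_0}-x_0\partial_{y_1}),
\]
where $\partial_v$ is the derivative in $z$ along $v$. These derivations have degree zero and kill $Q$, by Euler's identity. They span $\mf u$. Indeed, after subtracting a sum of $\tau_{\varphi,v}$, an element $\theta\in\mf u$ kills $x$ and $z$. It then satisfies $x_0\theta(y_0)+x_1\theta(y_1)=0$, so it is some $\eta_h$.

Let $\mf t$ and $\mf e$ be the spans of the $\tau_{\varphi,v}$ and of the $\eta_h$. Both formulas are $\SL_2$-equivariant, so as $\mf{sl}_2$-modules
\begin{equation}\label{eq:modules}
\mf u=\mf t\oplus\mf e,\qquad\mf t\simeq\Al_3\otimes V,\qquad
\mf e\simeq\bigoplus_{j=1}^d\Al_{3j-2}\otimes\mathrm{Sym}^{d-j}V^*.
\end{equation}
We have $[\mf u,\mf u]\subset\mf e$ and $[\mf e,\mf e]=0$, and a direct computation gives
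\begin{equation}\label{eq:brackets}
[\tau_{\varphi,v},\eta_h]=\eta_{\varphi\,\partial_vh},\qquad
[\tau_{x_0^3,v},\tau_{x_1^3,v}]=-\eta_{x_0^2x_1^2\,\partial_v^2f}.
\end{equation}
As $\partial_v^df=d!\,f(v)$, it follows that
\begin{equation}\label{eq:recover}
(\operatorname{ad}\tau_{x_0^3,v})^{d-1}(\tau_{x_1^3,v})=-d!\,f(v)\,\eta_{x_0^{3d-4}x_1^2}.
\end{equation}

\begin{lemma}\label{lem:ideal}
The subspace $\mf z=\{\eta_h\mid h\in\Al_{3d-2}\}$ is the smallest non-zero ideal of $\mf g_f$.
\end{lemma}

\begin{proof}
We first show that $\mf z$ is the centraliser of the ideal $\mf u$. The algebra $\mf{sl}_2\oplus\mf a$ acts faithfully on $\mf u/\mf e=\Al_3\otimes V$, while $\mf u$ acts trivially there. So an element $\theta$ of the centraliser lies in $\mf u$. Bracketing $\theta$ with $\eta_h$, for $h=x_0^{3d-5}z_i$, shows that its component in $\mf t$ vanishes. Finally, by \eqref{eq:brackets}, an element $\eta_h$ centralises $\mf u$ if and only if $h$ does not depend on $z$.

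Thus $\mf z$ is an ideal. Since $\mf u$ acts nilpotently on $\mf g_f$, every non-zero ideal meets $\mf z$ non-trivially, by Engel's theorem. It then contains $\mf z$, which is an irreducible $\mf{sl}_2$-module.
\end{proof}

\begin{proposition}\label{prop:recover}
If $\mf g_f\simeq\mf g_{f'}$, then $f$ and $f'$ differ by a linear change of variables.
\end{proposition}

\begin{proof}
Let $\Phi\colon\mf g_f\to\mf g_{f'}$ be an isomorphism. We mark the objects attached to $f'$ with a prime. By Lemma~\ref{lem:ideal}, $\Phi(\mf z)=\mf z'$. As $\dim\mf z=3d-1$, the two forms have the same degree.

The sum of $\mf{sl}_2$ and a Levi subalgebra of $\mf a$ is a Levi subalgebra of $\mf g_f$. By Schur's lemma $\mf a$ acts on $\mf z$ by scalars, so $\mf{sl}_2$ is the only simple factor of this Levi subalgebra acting non-trivially on $\mf z$. Levi subalgebras are conjugate, and all automorphisms of $\mf{sl}_2$ are inner. After composing with an automorphism of $\mf g_{f'}$, we may therefore assume that $\Phi$ is the identity on $\mf{sl}_2$.

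By \eqref{eq:modules}, $\mf t$ is the isotypic component of type $\Al_3$ in $\mf g_f$. Schur's lemma now provides $\beta\in\GL(V)$ and $\lambda\in\k^*$ with
\[
\Phi(\tau_{\varphi,v})=\tau'_{\varphi,\beta v},\qquad\Phi(\eta_h)=\lambda\eta'_h\quad\text{for }h\in\Al_{3d-2}.
\]
Applying $\Phi$ to \eqref{eq:recover} gives $f'(\beta v)=\lambda f(v)$ for all $v$. Rescaling $\beta$ removes $\lambda$.
\end{proof}

\section{Proof of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We use the notation of Section~\ref{s:frames}, with any $m\geq a+2$. By Lemma~\ref{lem:rational}, we can choose birational maps $X_p\rat\p^n$. Let $G_p$ be the image of $S\times\Gamma_p$ in $\Cr_n(\k)$. Then (1) holds.

Let $G'\subset\Bir(X_p)$ be an algebraic subgroup containing $S$. By Lemma~\ref{lem:criterion} and Proposition~\ref{prop:fieldsX}, we have $\Lie(G')=\mf{sl}_m\oplus\mf h'$ with $\mf h'\subset\Lie(\Gamma_p)$. Since $\dim\Gamma<\dim S$, this Lie algebra has only one simple ideal of dimension $\dim S$. So $G'$ normalises $S$, and $G'\subset S\times\Gamma_p$ by Proposition~\ref{prop:maps}. This is (2).

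If $p'=\gamma p$, the isomorphism $\gamma\colon X_p\to X_{p'}$ conjugates $G_p$ to $G_{p'}$, hence $G_p^\circ$ to $G_{p'}^\circ$. Conversely, a birational map conjugating $G_p^\circ$ to $G_{p'}^\circ$ conjugates $S$ to $S$, by the same dimension argument. Then $p'\in\Gamma p$ by Proposition~\ref{prop:maps}. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Proposition~\ref{prop:prescribe} and Corollary~\ref{cor:maximal} show that (1) implies (3), which implies (2). If $H$ is solvable, so is every extension of $H$ by a unipotent group. Such an extension is not maximal in $\Cr_n(\k)$: this is clear if it is trivial, and follows from Proposition~\ref{prop:solvable} otherwise. So (2) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Corollary~\ref{cor:maximal}, the group $G_f$ of \S\ref{ss:line} acts transitively on a rational variety of dimension $n$ and is maximal. A linear change of variables identifies the graded rings attached to $f$ and $f'$, so (3) implies (1). Clearly (1) implies (2), and (2) implies (3) by Proposition~\ref{prop:recover}.
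\end{proof}

\section{Maximal subgroups over an irrational base}\label{s:base}

For a connected linear algebraic group $\Gamma$, let $X(\Gamma)$ be the variety of Definition~\ref{def:Xp} attached to the trivial module $W=\k$. The group $S\times\Gamma$ acts faithfully on it, where $S=\PGL_m$.

\subsection{Over an abelian variety}

\begin{proposition}\label{prop:abelian}
Let $H$ be a connected algebraic group, $\Gamma\subset H$ its largest connected linear subgroup, and $A=H/\Gamma$. Put $X=X(\Gamma)$ and $n=\dim X$. Then $X_H=H\times^\Gamma X$ is birational to $A\times\p^n$, and $S\times H$ is a maximal connected algebraic subgroup of $\Bir(X_H)$.
\end{proposition}

\begin{proof}
By Chevalley's structure theorem, $\Gamma$ is normal and $A$ is an abelian variety. If $X=(S\times\Gamma)/E$, then $X_H=(S\times H)/E$. It has a projection $\pi\colon X_H\to A$ with fibre $X$. An element of $S\times H$ acting trivially on $X_H$ lies in $S\times\Gamma$ and acts trivially on $X$, so the action is faithful. The generic fibre of $\pi$ is the twist of $X$ by a $\Gamma$-torsor over $\k(A)$. It is rational by Lemma~\ref{lem:rational}.

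After the faithfully flat base change $H\to A$, the morphism $\pi$ becomes the projection $H\times X\to H$. The normal subgroup $S\times\Gamma$ acts on the fibre above $h$ through its action on $X$, composed with conjugation by $h^{-1}$. By Proposition~\ref{prop:fieldsX} and flat base change, the natural maps
\[
\Ol_A\to\pi_*\Ol_{X_H},\qquad\Ol_A\otimes\Lie(S\times\Gamma)\to\pi_*T_{X_H/A}
\]
are thus isomorphisms. As $A$ is complete with trivial tangent bundle, we get
\[
h^0(X_H,T_{X_H})\leq\dim(S\times\Gamma)+\dim A=\dim(S\times H).
\]
We conclude by Lemma~\ref{lem:criterion}.
\end{proof}

\subsection{Over a base without connected symmetries}

In this subsection, $H$ is a connected linear algebraic group with Lie algebra $\mf h$, and $X=X(H)$. We let $Y$ be a variety such that $\Bir(Y)$ has no non-trivial connected algebraic subgroup, and we put $F=\k(Y)$. The group $S\times H$ acts on the first factor of $X\times Y$.

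\begin{lemma}\label{lem:product}
Every connected algebraic subgroup $G'\subset\Bir(X\times Y)$ containing $S$ has the form $S\times H'$. The group $H'$ acts trivially on $Y$, and it acts on the generic fibre $X_F$ through a homomorphism $\rho\colon H'_F\to H_F$ of algebraic groups over $F$.
\end{lemma}

\begin{proof}
The locus where all elements of $\Lie(G')$ are regular is $S$-stable. After shrinking $Y$ to a smooth affine variety, it is all of $X\times Y$. By Proposition~\ref{prop:fieldsX},
\[
\Lie(G')\subset\bigl(\mf{sl}_m\otimes\Ol(Y)\bigr)\oplus\bigl(\mf h\otimes\Ol(Y)\bigr)\oplus H^0(Y,T_Y),
\]
and $S$ acts trivially on the last two summands. Decomposing under $S$, we obtain $\Lie(G')=(\mf{sl}_m\otimes F_0)\oplus\Lie(G')^S$, for a finite-dimensional subspace $F_0\subset F$ containing $\k$. Taking brackets shows that $F_0$ is closed under multiplication, so $F_0=\k$. Thus $G'=S\times H'$, where $H'$ is the neutral component of the centraliser of $S$.

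The group $H'$ preserves $\k(X\times Y)^S=F$. It therefore acts rationally on $Y$, and this action is trivial by assumption. The first component $H'\times X\times Y\rat X$ of its action is $S$-equivariant. For $(h',y)$ in a dense open subset of $H'\times Y$, it thus restricts to an $S$-equivariant morphism $X\to X$. Such a morphism is an automorphism, hence an element $\rho(h',y)\in H$, by Proposition~\ref{prop:maps} and the triviality of the centre of $S$. As $H$ acts freely on $X$, evaluation at one point shows that $\rho$ is a rational map. It is multiplicative in $h'$, so it defines a homomorphism $H'_F\to H_F$.
\end{proof}

\begin{proposition}\label{prop:reductive}
If $H$ is reductive, then $S\times H$ is maximal in $\Bir(X\times Y)$.
\end{proposition}

\begin{proof}
Let $G'=S\times H'$ be a connected algebraic subgroup containing $S\times H$, with $\rho$ as in Lemma~\ref{lem:product}. The differential of $\rho$ identifies $\mf h'=\Lie(H')$ with a finite-dimensional $\k$-subalgebra of $\mf h\otimes F$ containing $\mf h$.

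Write $\mf h=\mf c\oplus\bigoplus\mf h_i$, with $\mf c$ central and the $\mf h_i$ simple. Decomposing under $\bigoplus\mf h_i$, we get $\mf h'=\mf c'\oplus\bigoplus(\mf h_i\otimes F_i)$ with $\mf c'\subset\mf c\otimes F$. As before, each $F_i$ is a finite-dimensional subalgebra of $F$, so $F_i=\k$.

Let $\chi$ be a character of $H$. Then $\chi\circ\rho$ is a character of $H'_F$, and every such character is defined over the algebraically closed field $\k$. Hence $d\chi(\mf c')\subset\k$. The forms $d\chi$ span the dual of $\mf c$, so $\mf c'=\mf c$. Thus $H'=H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:D} and Proposition \ref{prop:E}}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Part (1) is Proposition~\ref{prop:abelian}. For (2), the case $g(C)=0$ follows from Theorem~\ref{thm:A}. The case $g(C)=1$ follows from (1), applied to the group $H\times C$.

Let $g(C)\geq2$, so that $\Bir(C)$ is finite. If $H$ is reductive, we apply Proposition~\ref{prop:reductive} with $Y=C$. Suppose that $H$ is not reductive and is a direct factor of a connected algebraic subgroup $G\subset\Bir(C\times\p^n)$. The centre of the unipotent radical of $H$ is then a non-trivial normal vector subgroup of $G$. Every birational transformation of $C\times\p^n$ preserves the projection to $C$, and the connected group $G$ acts trivially on $C$. Lemma~\ref{lem:enlarge}, applied to a non-constant $t\in\k(C)$, shows that $G$ is not maximal.
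\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
By \cite{BCSS}, there is an irrational complex threefold $Y$ such that $Y\times\p^3$ is rational. Since $Y$ is a rationally connected irrational threefold, $\Bir(Y)$ has no non-trivial connected algebraic subgroup \cite[Corollary 2.5.9]{BFT22}. Take $X=X(\G_a)$. It is rational of dimension at least $3$, so $X\times Y$ is rational.

Let $G'=S\times H'$ be a connected algebraic subgroup of $\Bir(X\times Y)$ containing $S$. By Lemma~\ref{lem:product}, $H'$ is contained in the commutative group $\G_a(F)$. Let $\partial$ be the vector field of the $\G_a$-action on $X$, and choose $\varphi\in F$ with $\varphi\partial\notin\Lie(G')$. The one-parameter subgroup $\mathbb C\varphi\subset\G_a(F)$ commutes with $G'$. Together they generate a connected algebraic subgroup larger than $G'$. So no maximal connected algebraic subgroup contains $S$.
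\end{proof}

\begin{thebibliography}{99}

\bibitem{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc and P.~Swinnerton-Dyer. Vari\'et\'es stablement rationnelles non rationnelles. \emph{Ann. of Math.} 121 (1985), 283--318.

\bibitem{BFT22} J.~Blanc, A.~Fanelli and R.~Terpereau. Connected algebraic groups acting on three-dimensional Mori fibrations. \emph{Int. Math. Res. Not.} (2023). arXiv:1912.11364.

\bibitem{BFT23} J.~Blanc, A.~Fanelli and R.~Terpereau. Automorphisms of $\p^1$-bundles over rational surfaces. \emph{\'Epijournal G\'eom. Alg\'ebrique} 6 (2022).

\bibitem{BF} J.~Blanc and E.~Floris. Connected algebraic groups acting on Fano fibrations over $\p^1$. arXiv:2011.04940.

\bibitem{Bri} M.~Brion. On automorphisms and endomorphisms of projective varieties. In \emph{Automorphisms in birational and affine geometry}, Springer, 2014, 59--81.

\bibitem{BK} M.~Brion and S.~Kumar. \emph{Frobenius splitting methods in geometry and representation theory}. Progr. Math. 231, Birkh\"auser, 2005.

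\bibitem{Dem} M.~Demazure. Sous-groupes alg\'ebriques de rang maximum du groupe de Cremona. \emph{Ann. Sci. \'Ecole Norm. Sup.} 3 (1970), 507--588.

\bibitem{Enr} F.~Enriques. Sui gruppi continui di trasformazioni cremoniane nel piano. \emph{Rend. Accad. Lincei} (1893).

\bibitem{EF} F.~Enriques and G.~Fano. Sui gruppi continui di trasformazioni cremoniane dello spazio. \emph{Ann. Mat. Pura Appl.} 26 (1897).

\bibitem{FFZ} A.~Fanelli, E.~Floris and S.~Zimmermann. Maximal subgroups in the Cremona group. arXiv:2311.04703.

\bibitem{Flo} M.~Florence. Realisation of linear algebraic groups as automorphism groups. arXiv:2311.04118.

\bibitem{FlZ} E.~Floris and S.~Zikas. Umemura quadric fibrations and maximal subgroups of $\Cr_n(\mathbb C)$. arXiv:2402.05021.

\bibitem{FoZ} P.~Fong and S.~Zikas. Connected algebraic subgroups not lying in a maximal one. arXiv:2201.09682.

\bibitem{FZ} P.~Fong and S.~Zimmermann. Automorphism groups of Mori Del Pezzo fibrations over an irrational curve. arXiv:2603.26416.

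\bibitem{GP} N.~L.~Gordeev and V.~L.~Popov. Automorphism groups of finite dimensional simple algebras. \emph{Ann. of Math.} 158 (2003), 1041--1065.

\bibitem{Kol} J.~Koll\'ar. Automorphisms of unstable $\p^1$-bundles. arXiv:2405.18201.

\bibitem{Miy} T.~Miyata. Invariants of certain groups I. \emph{Nagoya Math. J.} 41 (1971), 69--73.

\bibitem{RUvS} A.~Regeta, C.~Urech and I.~van Santen. The structure of algebraic families of birational transformations. arXiv:2409.06475.

\bibitem{Ros} M.~Rosenlicht. A remark on quotient spaces. \emph{An. Acad. Brasil. Ci.} 35 (1963), 487--489.

\bibitem{Ume} H.~Umemura. On the maximal connected algebraic subgroups of the Cremona group II. In \emph{Algebraic groups and related topics}, Adv. Stud. Pure Math. 6, 1985, 349--436.

\bibitem{Wei} A.~Weil. On algebraic groups of transformations. \emph{Amer. J. Math.} 77 (1955), 355--391.

\end{thebibliography}

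\end{document}
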